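\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand\bbZ{{\mathbb Z}}
\newcommand\bbQ{{\mathbb Q}}
\newcommand\bbR{{\mathbb R}}
\newcommand\bbC{{\mathbb C}}
\newcommand\bbT{{\mathbb T}}
\newcommand\bbP{{\mathbb P}}
\newcommand\cD{{\mathcal D}}
\newcommand\cL{{\mathcal L}}
\newcommand\Tlog{T^{\log}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\epsilon}{\varepsilon}

\title[Floer theory in complements of singular divisors]{Monotone Lagrangian Floer theory in complements of singular divisors}
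\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Floer homology for monotone Lagrangians in the complement of a simple normal crossing symplectic divisor, and in any smooth Zariski open subset of a compact subvariety of a K\"ahler manifold. No positivity or convexity is assumed. This extends a theorem of Daemi and Fukaya on smooth divisors, and proves the part of their conjecture on normal crossings that concerns Floer homology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a symplectic manifold obtained in one of the following two ways.
\begin{enumerate}
\item[(I)] $M=X\setminus\cD$, where $(X,\omega)$ is closed and $\cD=\cD_1\cup\dots\cup\cD_d$ is a simple normal crossing divisor in the sense of \cite[Definition 2.1]{FMZ}. This means that the $\cD_i$ are transversal closed submanifolds of codimension $2$, that all their intersections are symplectic, and that the symplectic orientation of each intersection is its intersection orientation.
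\item[(II)] $M=Y\setminus Z$, where $Y$ is a compact irreducible analytic subvariety of a K\"ahler manifold, $Z\subsetneq Y$ is a closed analytic subset containing the singular locus, and $\omega$ is the restriction of the K\"ahler form.
\end{enumerate}
Every smooth quasi-projective variety with a Fubini--Study form is of type (II). We fix some terminology and then state the result.

\begin{definition}
A closed Lagrangian $L\subset M$ is {\it monotone in $M$} if there is $c>0$ such that $\omega=c\mu$ on $\pi_2(M,L)$, where $\mu$ is the Maslov index. Its {\it minimal Maslov number} $N_L$ is the least positive value of $\mu$ on $\pi_2(M,L)$, or $\infty$ if there is none. Hamiltonian isotopies are always generated by functions with compact support in $M$.
\end{definition}

We write $\Lambda$ for the Novikov field of sums $\sum a_iT^{\lambda_i}$ with $a_i\in\bbQ$, $\lambda_i\in\bbR$ and $\lambda_i\to+\infty$.

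\begin{introthm}\label{main}
Let $M$ be of type {\rm (I)} or {\rm (II)}. To any two closed, oriented and spin Lagrangians $L_0,L_1$ that are monotone in $M$, one can associate a $\Lambda$-vector space $HF(L_1,L_0;M)$ with the following properties.
\begin{enumerate}
\item If $L_0$ and $L_1$ are transversal, then $\dim_\Lambda HF(L_1,L_0;M)\le\#(L_0\cap L_1)$.
\item If $L_i'$ is Hamiltonian isotopic to $L_i$ for $i=0,1$, then
\[HF(L_1,L_0;M)\cong HF(L_1',L_0';M).\]
\item If $L_0$ and $L_1$ are Hamiltonian isotopic, or one of them is simply connected, then the group can be defined over $\bbQ$ instead of $\Lambda$.
\item If $L_0=L_1=L$, there is a spectral sequence with $E^2=H_*(L;\bbQ)$ converging to $HF(L,L;M)$. For connected $L$, the differential of $E^r$ has degree $(r-1)N_L-1$.
\end{enumerate}
\end{introthm}

In particular, if $N_L>\dim L+1$, then $L$ meets each of its transversal Hamiltonian images in at least $\dim H_*(L;\bbQ)$ points. As an example of type (II), take the smooth locus of an irreducible hypersurface of degree at most $k$ in $\bbP^k$, with arbitrary singularities. By adjunction, every closed Lagrangian in it with $H^1(L;\bbR)=0$ is monotone.

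For closed $M$, monotone Floer homology and its spectral sequence are due to Oh \cite{Oh1,Oh2}. Daemi and Fukaya \cite{DF1,DF2,DF3} proved Theorem \ref{main} for the complement of a smooth divisor, assuming that both minimal Maslov numbers exceed $2$ or that the Lagrangians are Hamiltonian isotopic. They conjectured that their theorem extends to normal crossings \cite[Conjecture 6.6]{DF3}. Case (I) proves this, with normal crossings understood as in \cite{FMZ}. The same conjecture also predicts $A_\infty$-structures, which we do not construct.

Closed curves relative to normal crossing divisors have been studied in algebraic geometry \cite{GS,AC}, by Parker using exploded manifolds \cite{Pa}, and by Tehrani \cite{T1,T2}, who proves compactness in general and transversality for simple curves. Disks in multiple symplectic cuts are treated with stabilizing divisors in \cite{VW}. More recently, Xu \cite{Xu} has suggested an approach to relative theories through stratified perturbations. Rabah \cite{Ra} has constructed integral Floer homology for Lagrangians that are unobstructed in a closed manifold, a condition we do not impose in $X$. We know of no earlier construction that covers (I) or (II).

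\begin{remark}\label{rem:scope}
If both minimal Maslov numbers exceed $2$, our operator $\partial$ squares to zero and $HF$ is its homology. In general we prove that $\partial^2$ is diagonal in the basis of intersection points, and $HF$ is the homology of $\partial$ on $\ker\partial^2$. This suffices for all four properties. One expects $\partial^2$ to be a difference of disk potentials, as in \cite[Section 4]{DF3}, so that $HF$ should vanish when the potentials differ. We do not prove this. Nor do we compare our groups with those of \cite{DF3} when $\cD$ is smooth.
\end{remark}

The difficulty is that strips in $M$ can converge to configurations with multiply covered spheres in the divisor, over which monotonicity gives no control. Two points in our treatment of these limits deserve mention.

The first is the perturbation. We do not use Kuranishi structures. To each map we attach finitely many disks in its domain, called {\it frames}, on which the map is close to one of finitely many models. An explicit formula turns an ordering of the frames into an inhomogeneous term, and we average over the orderings. Frames are natural under affine changes of coordinates, so the same formula perturbs every bubble. Multi-valued perturbations go back to \cite{FO,LT}; see also \cite{Sa}. Frames are relatives of the local transversals of \cite{FO} and of the quasi components of \cite[Subsection 3.3]{DF3}. The idea of ordering marked points, dividing by a factorial and excluding bubbles by a dimension count is due to Cieliebak and Mohnke \cite{CM}, and was brought to Floer theory in \cite{CW}. Unlike these two works, we need no Donaldson divisor and no rationality assumption.

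The second point is the dimension count. Limits of strips in $M$ are logarithmic curves in essentially the sense of \cite{T1}. We prove the version we need directly, and show that the rescaling parameters of the limit lie in a torus whose dimension is less than the number of nodes. This gives codimension two. No sphere is ever glued, so the toric singularities of the logarithmic moduli spaces play no role.

Section \ref{sec:def} sets up the equation and defines Floer homology, assuming Theorem \ref{thm:regular}. That theorem is proved in Section \ref{sec:reg}. Theorem \ref{main} is deduced in Section \ref{sec:proof}, and Section \ref{sec:gen} lists some remaining questions.

\begin{remark}\label{rem:signs}
All strips that we count lie in $M$, and their linearized operators are compact perturbations of ordinary Cauchy--Riemann operators. The spin structures therefore orient the moduli spaces, compatibly with gluing, as in \cite[Chapter 8]{FOOO} or \cite[Sections 11, 12]{Se}. Spin structures are transported along isotopies, and in (4) both copies of $L$ carry the same one. We assume from now on that the Lagrangians are connected. The general case follows by summing over pairs of components.
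\end{remark}

\section{Floer homology from a multi-valued equation}\label{sec:def}

\subsection{Logarithmic Almost Complex Structures}

In case (II), resolution of singularities \cite{Hi,BM} gives a composition of blow-ups $\pi:X\to Y$ with centers over $Z$, such that $X$ is smooth and $\cD=\pi^{-1}(Z)$ is a simple normal crossing divisor. We fix one, so that $M=X\setminus\cD$ in both cases. We also fix a metric on $X$, and Hermitian line bundles $\cL_i$ with transversal sections $s_i$ whose co-oriented zero sets are the $\cD_i$. In case (II) the $s_i$ are taken to be holomorphic.

\begin{definition}
An almost complex structure $J$ on $X$ is {\it logarithmic} if each $\cL_i$ has a unitary connection $\nabla$ for which $\nabla s_i:TX\to\cL_i$ is complex linear.

Let $K\subset M$ be compact. A pair $(\Omega,J)$ is {\it $K$-admissible} if $\Omega$ is a symplectic form on $X$ taming the logarithmic structure $J$, if $\Omega|_M=\omega+d\alpha$ with $\alpha=0$ near $K$, and if $J$ is $\omega$-compatible on $K$.
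\end{definition}

The connection is unique, because an imaginary $1$-form of type $(1,0)$ is zero. In families we require it to vary smoothly. To check that $J$ is logarithmic, it suffices to find a suitable connection near $\cD_i$, unitary or not. Indeed, one can patch it with the connection that makes $s_i$ parallel away from $\cD_i$, and then adjust the $(1,0)$-part.

\begin{lemma}\label{lem:J}
For each $K$ there is a distinguished path component $\mathcal J(K)\neq\emptyset$ of the space of $K$-admissible pairs, and $\mathcal J(K')\subset\mathcal J(K)$ if $K\subset K'$.
\end{lemma}

\begin{proof}
In case (II), some divisor supported on $\cD$ is $\pi$-ample. Its line bundle has a curvature form $\theta$ such that $\pi^*\omega+\delta\theta$ is K\"ahler for small $\delta>0$, and $\theta=dd^c\varphi$ on $M$. Let $\kappa\in C^\infty_c(M)$ equal $1$ near $K$. For small $\delta$, the form $\pi^*\omega+\delta(\theta-dd^c(\kappa\varphi))$ is still K\"ahler, and it forms a $K$-admissible pair with the complex structure. The admissible forms for this complex structure are a convex set, which determines $\mathcal J(K)$.

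In case (I) we use \cite[Theorem 2.13]{FMZ}. It concerns a family of symplectic forms for which $\cD$ is a simple normal crossing divisor, parametrized by a compact manifold $B$. Such a family can be deformed, through such forms and by adding $d\alpha$ with $\alpha=0$ near $K$, to a family with regularizations. The deformation is relative to $\partial B$ if regularizations are already given near $\partial B$. We need only one property of a form $\Omega$ with a regularization: the $\Omega$-orthogonal complement $N_i$ of $T\cD_i$ lies in $T\cD_j$ along $\cD_i\cap\cD_j$, for $j\ne i$. Taking $B$ to be a point and then an interval, we obtain such forms from $\omega$, and a path of such forms between any two of them.

The metrics with $N_i\perp T\cD_i$ for all $i$ form a convex set. It is nonempty, by induction over the strata starting from the deepest. Polar decomposition gives an $\Omega$-compatible $J$ preserving each $T\cD_i$. Fix auxiliary connections $\nabla$ on the $\cL_i$. We now correct $(\Omega,J)$ in two steps.

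Along $\cD_i$ there is a unique antilinear endomorphism $\gamma_i$ of $\cL_i$, of norm less than $1$, such that $(1+\gamma_i)\nabla s_i$ is complex linear. Extend it to $X$ with norm less than $1$, and put $s_{i,r}=(1+r\gamma_i)s_i$ for $r\in[0,1]$. Choose vector fields $V_r$ vanishing near $K$ with
\[\nabla_{V_r}s_{i,r}=-\gamma_is_i\quad\text{near }\cD_i,\qquad i=1,\dots,d.\]
These affine conditions are locally solvable by transversality, hence globally solvable by a partition of unity. The flow $\psi_r$ of $V_r$ preserves $\cD_i$, and $s_{i,r}$ is parallel along the flow lines near $\cD_i$. After pulling $(\Omega,J)$ back by $\psi_1$, we may therefore assume that $\nabla s_i$ is complex linear at the points of $\cD_i$. This changes $\Omega$ by the differential of a form vanishing near $K$.

Again by transversality and a partition of unity, there is an endomorphism $A$ of $TX$ with $\nabla s_i\circ A=\sqrt{-1}\,\nabla s_i$ near $\cD_i$, which equals $J$ near $K$ and is as $C^0$-close to $J$ as we wish. The almost complex structure $A(-A^2)^{-1/2}$, defined by the power series, satisfies the same identities and is tame. So it forms a $K$-admissible pair with $\Omega$.

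Each choice after that of the regularized form lies in a convex set and can be made in families. Hence the resulting path component is well defined. A construction for $K'$ is also one for $K$.
\end{proof}

Let $\bbT=(\bbC^*)^d$, and let $\widehat X\to X$ be the principal $\bbT$-bundle of tuples $(x,\zeta_1,\dots,\zeta_d)$ with $0\ne\zeta_i\in\cL_{i,x}$. Define
\[\Pi:\widehat X\to\bbC^d,\qquad \Pi(x,\zeta)=(s_i(x)/\zeta_i)_i.\]
This is a submersion because the $\cD_i$ are transversal, and $\Pi(g\cdot\hat x)=g^{-1}\Pi(\hat x)$ for $g\in\bbT$. So $\ker d\Pi$ descends to a bundle $\Tlog$ on $X$, the {\it logarithmic tangent bundle}. Its sections are the invariant vector fields on $\widehat X$ tangent to the fibers of $\Pi$. They project to vector fields on $X$.

A logarithmic $J$ lifts, by its connections, to a structure $\widehat J$ on $\widehat X$ for which $\Pi$ and the action of $\bbT$ are holomorphic. Thus $\Tlog$ is a complex bundle. The fiber $\Pi^{-1}(1,\dots,1)$ is identified with $(M,J)$, and $\Tlog|_M=TM$.

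\subsection{Frames}

Let $\Delta$ be the open unit disk and $\Aff$ the group of maps $\phi(w)=aw+b$ with $a\in\bbC^*$, $b\in\bbC$. Put $U=\{|a-1|<1/4,\ |b|<1/8\}\subset\Aff$. Fix a radial bump function $\beta\ge0$ supported in $\Delta$ and equal to $1$ for $|w|\le1/2$. For a bounded measurable $g:\Delta\to\bbC$, define
\[
\mathsf d(g)=\frac1{\delta_0}\int\beta(w)|g(w)-w|^2,\qquad
\mathsf s(g)=\int\beta(4w)\,(g(w)-w)\,(1,\bar w)\in\bbC^2 .
\]
The constant $\delta_0$ is fixed by the next lemma.

\begin{lemma}\label{lem:slice}
There are $\delta_0,c_0>0$ such that, whenever $\mathsf d(g)\le1$, the map $\psi\mapsto\mathsf s(g\circ\psi)$ is a smooth open embedding of $U$ in $\bbC^2$. If moreover $g\in W^{1,1}$, then $\int_\Delta|dg|\ge c_0$.
\end{lemma}

\begin{proof}
For $g(w)=w$ the map is $(a,b)\mapsto(c_1b,c_2(a-1))$ with $c_1,c_2>0$. In general, a change of variables moves $\psi$ onto the smooth test functions, whose supports stay in $\{|w|\le1/2\}$. So the map is smooth and differs from this affine isomorphism by $O(\sqrt{\delta_0})$ in $C^1$. Since $U$ is convex, the first claim follows. Integration by parts shows that $\int\beta(4w)\,\partial g/\partial w$ is within $O(\sqrt{\delta_0})$ of $c_1$, which gives the second.
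\end{proof}

Let $S=\bbR\times[0,1]\subset\bbC$, with coordinate $z=\tau+\sqrt{-1}\,t$ and interior $S^\circ$, and put $\mathsf h(z)=t(1-t)/2$. Fix a smooth $\rho:[0,\infty)\to[0,1]$ with $\rho(0)=1$ which is positive exactly on $[0,1)$. Let $F$ be a finite set of smooth functions $X\to\bbC$.

\begin{definition}
A {\it frame} of a map $u:\bbC\to X$ is a pair $(f,\phi)\in F\times\Aff$ with
\[\mathsf s(f\circ u\circ\phi)=0,\qquad \mathsf d(f\circ u\circ\phi)\le1.\]
Its {\it weight} is $\chi=\rho(\mathsf d(f\circ u\circ\phi))$, and its {\it center} is $b=\phi(0)$. For a map $u:S\to X$ we also require $b\in S^\circ$ and $|a|\le\mathsf h(b)$, and we multiply the weight by $\rho(|a|^2/\mathsf h(b)^2)$. A frame is {\it active} if $\chi>0$.
\end{definition}

By Lemma \ref{lem:slice}, frames are {\it separated}: if $(f,\phi)$ and $(f,\phi')$ are frames of $u$ and $\phi^{-1}\phi'\in U$, then $\phi=\phi'$. They also persist. If $u'$ is close to $u$ in measure near $\phi(\overline\Delta)$, there is a unique $\phi'$ near $\phi$ with $\mathsf s(f\circ u'\circ\phi')=0$. We call $(f,\phi')$ the {\it continuation} of $(f,\phi)$ and define its weight by the same formula. It is a frame whenever this weight is positive. After the change of variables used above, the implicit function theorem shows that $\phi'$ and its weight are smooth functions of $u'\in C^0$. Finally, if $u_n\to u$ locally in measure and frames of $u_n$ converge in $F\times\Aff$, then the limit is a frame of $u$ and the weights converge.

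\begin{lemma}\label{lem:frames}
There are $C_F,\hbar>0$, depending only on $F$, with the following properties. Let $u$ be a continuous map from $S$ or $\bbC$ to $X$, with $du\in L^2$, which converges to a point at each end.
\begin{enumerate}
\item Every frame satisfies $\int_{\phi(\Delta)}|du|^2\ge\hbar$.
\item The sum over all frames satisfies $\big\|\sum|a|^{-1}1_{\phi(\Delta)}\big\|_{L^2}\le C_F\|du\|_{L^2}$. In particular there are at most $C_F^2\|du\|_{L^2}^2/\pi$ frames.
\item If $u'$ is sufficiently $C^0$-close to $u$, each frame of $u'$ is the continuation of a frame of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slice}, the mean of $|du|$ over $\phi(\Delta)$ is at least $c/|a|$, where $c>0$ depends on $F$. This gives (1).

Fix a point $z$ and an integer $k$. The frames with $z\in\phi(\Delta)$ and $2^k\le|a|<2^{k+1}$ lie in a left translate of a fixed compact subset of $\Aff$. By separation, their number is bounded independently of $u$, $z$ and $k$. Summing a geometric series, we see that the function in (2) is at most $C\sup\{|a|^{-1}\mid z\in\phi(\Delta)\}$ at $z$. This is bounded by a constant times the Hardy--Littlewood maximal function of $|du|$. The maximal inequality in $L^2$ proves the estimate. Each summand is nonnegative and has squared norm $\pi$, which bounds the number of frames.

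For (3), let $u_n\to u$ uniformly and let $(f,\phi_n)$ be frames of $u_n$. If $\phi_n$ left every compact subset of $\Aff$, a subsequence of $u_n\circ\phi_n$ would converge almost everywhere to a constant, contradicting Lemma \ref{lem:slice}. So a subsequence converges to a frame of $u$, and (3) follows.
\end{proof}

We say that $F$ {\it detects} a compact set $\mathcal C$ of almost complex structures if, for every $J$ in a $C^\infty$-neighborhood of $\mathcal C$, every nonconstant $J$-holomorphic sphere $\bbC\cup\{\infty\}\to X$ has an active frame. No bound on the energy is imposed.

\begin{lemma}\label{lem:detect}
Every compact set $\mathcal C$ is detected by some finite set $F$.
\end{lemma}

\begin{proof}
We use Brody's reparametrization argument \cite{Br}. Let $f_1,f_2,\dots$ be smooth and dense in $C^0(X,\bbC)$. If the claim fails, there are $J_n\to J\in\mathcal C$ and nonconstant $J_n$-holomorphic spheres $v_n$ with no active frame for $\{f_1,\dots,f_n\}$. After an affine reparametrization, $|dv_n|\le|dv_n(0)|=1$ on $\bbC$. A subsequence converges in $C^\infty_{\rm loc}$ to a $J$-holomorphic map $v$, which is an embedding near $0$. For small $r>0$ choose $f$ with $f(v(rw))=w$ for $|w|\le2$, and take $f_k$ close to $f$. For large $n$, the function $f_k(v_n(rw))$ is then uniformly close to $w$. By Lemma \ref{lem:slice}, $v_n$ has an active frame $(f_k,\phi)$ with $\phi$ close to $w\mapsto rw$. This is a contradiction.
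\end{proof}

\subsection{The Perturbed Equation}

Let $\mathcal E$ be the space of smooth sections $\xi(w,x)$ of $\Tlog$ over $\bbC\times X$ that vanish for $|w|\ge1$. Fix a metric on $\Tlog$ and put $\Theta(\xi)=\xi/\sqrt{1+|\xi|^2}$, pointwise. The {\it position} of a frame on $S$ is the point $(b,f)$ of $P=S^\circ\times F$.

Suppose we are given $\epsilon>0$ and a sequence $\eta$ of smooth maps $\eta_l:P^l\to\mathcal E^l$, $l\ge1$. For an ordered list of frames $(f_j,\phi_j)$, $j=1,\dots,N$, with weights $\chi_j$ and positions $y_j$, we define
\begin{equation}\label{eq:xi}
\xi_j=\epsilon\,\Theta\Big(\sum_{j\in I\subset\{1,\dots,N\}}\Big(\prod_{k\in I}\chi_k\Big)\,\eta_{|I|}(y_I)_j\Big)\in\mathcal E .
\end{equation}
Here $y_I$ lists the $y_k$, $k\in I$, in increasing order of $k$, and the last subscript selects the entry corresponding to $j$. A frame of weight zero has $\xi_j=0$ and does not affect the others. With $w_j=\phi_j^{-1}$, our equation is
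\begin{equation}\label{eq:main}
\Big(du-\sum_{j=1}^N\xi_j(w_j,u)\,d\re w_j-\xi_0(z,u)\,d\tau\Big)^{0,1}=0 .
\end{equation}
The $(0,1)$-part is taken with respect to a family $J_z$ of logarithmic structures. The term $\xi_0$ is a compactly supported section of $\Tlog$ over $S^\circ\times X$.

Suppose that $\Omega$ tames the $J_z$, which range over a compact set. Then the density of $u^*\Omega$ is at least $c|du|^2-C|du^{0,1}|^2$ for some $c,C>0$. By Lemma \ref{lem:frames}\,(2), the $(0,1)$-part of the sum in \eqref{eq:main} has $L^2$-norm at most $C'\epsilon\|du\|_{L^2}$, whatever $\eta$ is. We call $\epsilon$ {\it small} if $2C(C'\epsilon)^2<c$. This condition depends on $\Omega$, $F$ and the $J_z$, and it is open in the $J_z$.

We use three kinds of data. A map with values in $\mathcal E^l$ {\it vanishes at infinity} if it tends to zero with all derivatives outside compact sets. Note that a center which approaches $\partial S$ goes to infinity in $P$.

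\begin{definition}
Let $L_0,L_1$ be transversal and contained in the interior of $K$. A {\it Floer datum} consists of a path $(\Omega,J_t)_{t\in[0,1]}$ in $\mathcal J(K)$ with constant $\Omega$, a set $F$ detecting $\{J_t\}$, a small $\epsilon$, and a sequence $\eta$. We require that each $\eta_l$ is invariant under simultaneous translation in $\tau$ and vanishes at infinity on $P^l/\bbR$. We put $J_z=J_t$ and $\xi_0=0$.
\end{definition}

Two Floer data $\mathfrak d_0,\mathfrak d_1$ with the same $K,\Omega,F$ are {\it joined} if there is a path
\[(L_{0,r},L_{1,r},J_{r,t},\epsilon_r)_{r\in[0,1]}\]
between them with the following properties. The $L_{i,r}$ are Hamiltonian isotopies, generated by functions $H_{i,r}$ supported in $K$. The pairs $(\Omega,J_{r,t})$ lie in $\mathcal J(K)$, the set $F$ detects $\{J_{r,t}\}$, and $\max\epsilon_r$ is small for this family.

Fix such a path. Also fix a smooth $\kappa:\bbR\to[0,1]$ equal to $0$ near $-\infty$ and to $1$ near $+\infty$. We write $\eta\,\natural\,\eta'=(1-\kappa(\tau_1))\eta+\kappa(\tau_1)\eta'$, where $\tau_1$ is the real part of the first center in $P^l$.

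\begin{definition}
Let $i,i'\in\{0,1\}$. A {\it continuation datum} from $\mathfrak d_i$ to $\mathfrak d_{i'}$ is a triple $(r,\xi_0,\eta)$. The function $r:\bbR\to[0,1]$ equals $i$ near $-\infty$ and $i'$ near $+\infty$. If $\eta^i$ denotes the sequence of $\mathfrak d_i$, then $\eta-\eta^i\,\natural\,\eta^{i'}$ is required to vanish at infinity on each $P^l$. We use $J_z=J_{r(\tau),t}$ and the boundary conditions $L_{0,r(\tau)}$, $L_{1,r(\tau)}$. In \eqref{eq:xi} we evaluate $\epsilon_{r(\tau)}$ at the center of the $j$-th frame.
\end{definition}

Given continuation data from $\mathfrak d_i$ to $\mathfrak d_{1-i}$ and back, translate them by $-R$ and $R$. For large $R$ we concatenate them, combining the two sequences by $\natural$. A {\it homotopy} is a family of continuation data, parametrized by $R\in[0,\infty)$, which is the constant datum $\mathfrak d_i$ at $R=0$ and is this concatenation for large $R$. One is obtained by linear interpolation. We also allow corrections of $\eta_l$ that vanish at infinity on $[0,\infty)\times P^l$, and corrections of $\xi_0$ that are supported in the translate by $-R$ of a fixed disk and tend to zero in $C^\infty$ as $R\to\infty$.

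A {\it solution} from $p$ to $q$ is a finite energy map $u:S\to M$ with the given boundary conditions, converging to the intersection points $p$ and $q$ as $\tau\to-\infty$ and $\tau\to+\infty$, which satisfies \eqref{eq:main} for some ordering of all its frames. For a homotopy, $R$ is part of the solution. We write $\ind u$ for the index of the usual linearized Cauchy--Riemann operator. With the convention $dH=\omega(X_H,\cdot)$, the {\it action}
\[
\mathcal A(u)=\int_Su^*\omega+\int_\bbR\big(H_{0,r(\tau)}(u(\tau,0))-H_{1,r(\tau)}(u(\tau,1))\big)\,r'(\tau)\,d\tau
\]
is invariant under deformations of $(u,r)$, by Stokes' theorem. For a Floer datum it is the area. Since $u(\partial S)\subset K$, we have $\int u^*\omega=\int u^*\Omega$. So the smallness of $\epsilon$ gives
\begin{equation}\label{eq:energy}
\|du\|_{L^2}^2\le C_1\mathcal A(u)+C_2,
\end{equation}
with $C_2=0$ for a Floer datum. For a homotopy the constants are independent of $R$.

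Let $u$ have $N$ frames. By Lemma \ref{lem:frames}\,(3), the continuations of these frames and their $N!$ orderings define $N!$ smooth sections on a neighborhood of $u$ in the space of $W^{1,4}$ maps. We call them the {\it branches} of the equation. The solutions near $u$ are the zeros of the branches, and they are smooth by elliptic regularity. The derivative of a branch is a Cauchy--Riemann operator plus an operator of finite rank, which comes from varying the frames and weights. So it is Fredholm of index $\ind u$. Two such local descriptions differ only by frames of weight zero. Hence on overlaps they give the same branches, up to repeating all of them equally often.

\subsection{The Definition of Floer Homology}

By the {\it dimension} of a solution we mean $\ind u-1$ for a Floer datum, where we divide by translations, $\ind u$ for a continuation datum, and $\ind u+1$ for a homotopy. In Section \ref{sec:reg} we define {\it regular} data and prove the following result.

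\begin{theorem}\label{thm:regular}
A Floer datum can be made regular by an arbitrarily small change of $\eta$, and of $J_t$ inside $K$. A continuation datum or homotopy with regular ends can be made regular by changing $(\xi_0,\eta)$ and keeping the ends. Regular data have the following properties.
\begin{enumerate}
\item All branches are transversal to zero.
\item A sequence of solutions from $p$ to $q$, of dimension at most $1$ and with action bounded above, has a subsequence converging to a possibly broken solution in $M$, without bubbling. The only possible exception is the case of a Floer datum with $p=q$, index $2$, and $\min(N_{L_0},N_{L_1})=2$.
\end{enumerate}
\end{theorem}

Let the data be regular. A solution $u$ of dimension $0$ with $N$ frames has a sign for each ordering for which it solves \eqref{eq:main}. Let $\mathfrak m(u)\in\bbQ$ be the sum of these signs divided by $N!$. By Theorem \ref{thm:regular}, only finitely many such solutions have action below a given bound. For a Floer datum we can therefore define
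\begin{equation}\label{eq:d}
CF(L_1,L_0)=\bigoplus_{p\in L_0\cap L_1}\Lambda\,p,\qquad
\partial p=\sum_q\sum_u\mathfrak m(u)\,T^{\mathcal A(u)}q,
\end{equation}
where $u$ runs over the solutions from $p$ to $q$ of dimension $0$. The same formula defines a map $\Phi$ for a continuation datum and a map $\mathfrak H$ for a homotopy.

\begin{lemma}\label{lem:glue}
Consider the solutions from $p$ to $q$ of dimension $1$ with a fixed action, outside the exceptional case of Theorem \ref{thm:regular}. Their ends, counted with signs and weights, add up to zero. A broken solution $(u,u')$ contributes $\pm\mathfrak m(u)\mathfrak m(u')$, and a solution $u$ at $R=0$ contributes $\pm\mathfrak m(u)$, with the usual signs.
\end{lemma}

\begin{proof}
By transversality, a broken limit has two pieces $u,u'$, both of dimension $0$. Let them have $N$ and $N'$ frames. As in Lemma \ref{lem:frames}\,(3), the frames of a map near the broken solution are among the $N+N'$ continuations. Fix an ordering of these.

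The perturbation in the corresponding branch is supported in two compact sets, one in each piece, and depends only on the restriction of the map to these sets. The terms of \eqref{eq:xi} that involve frames from both pieces tend to zero with all derivatives as the gluing length grows. The remaining terms converge to the perturbations of the two pieces for the induced orderings. If $u$ or $u'$ does not solve its equation for the induced ordering, this branch therefore has no zeros near $(u,u')$.

Otherwise Floer's gluing construction applies; see \cite{Fl1} and \cite[Section 3.3]{Sa}. Its cutoff functions are constant near the two compact sets, so they commute with the additional terms, up to errors tending to zero. Thus the error of the preglued map tends to zero, the right inverses of the pieces splice to a uniformly bounded right inverse, and the quadratic estimate is uniform. On the neck the equation is unperturbed, so exponential decay shows as usual that all nearby zeros are obtained. The branch has exactly one end at $(u,u')$, parametrized by the gluing length. Each pair of orderings is induced by $(N+N')!/(N!\,N'!)$ orderings of the union. Giving each branch the weight $1/(N+N')!$, we obtain the stated contribution.

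The total is zero by Stokes' theorem for weighted branched manifolds; compare \cite{Sa,CMS}. Explicitly, define the integral of a $1$-form supported near a solution as the average of its integrals over the oriented zero sets of the branches. This does not depend on the local description. A partition of unity then shows that the integral of $d\varphi$, for compactly supported $\varphi$, is the weighted sum of the boundary values of $\varphi$. Apply this to a function that equals $1$ except far out on the ends, where it is a cutoff function of the gluing length.
\end{proof}

For a Floer datum, Lemma \ref{lem:glue} shows that the coefficient of $q$ in $\partial^2p$ vanishes if $p\ne q$. So $\partial^2$ is diagonal, and it is zero if $N_{L_0},N_{L_1}>2$. We obtain a splitting preserved by $\partial$:
\begin{equation}\label{eq:split}
CF(L_1,L_0)=\ker\partial^2\oplus\im\partial^2 .
\end{equation}

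\begin{definition}
The {\it Floer homology} $HF(L_1,L_0;M)$ is the homology of the chain complex $(\ker\partial^2,\partial)$.
\end{definition}

Item (1) of Theorem \ref{main} is immediate. The group splits over the connected components $o$ of the space of paths in $M$ from $L_0$ to $L_1$.

\section{Construction of Regular Data}\label{sec:reg}

\subsection{Statement}

We first describe the limits of solutions. For $\sigma\in\bbC^*$ and $m\in\bbZ^d$, write $\sigma^m=(\sigma^{m_1},\dots,\sigma^{m_d})\in\bbT$.

Consider a finite tree with vertex set $V$, root $0$, and a nonempty set $E$ of edges, oriented away from the root. Suppose we are given vectors $m_e\in\bbZ^d$ for $e\in E$, and a subset $\Xi\subset V\times\{1,\dots,d\}$ containing all pairs $(0,i)$. For $\sigma\in(\bbC^*)^E$ put
\[\ell_v(\sigma)=\prod_{e\text{ between $0$ and $v$}}\sigma_e^{m_e}\in\bbT .\]
Replace by zero the entries of $(\ell_v(\sigma))_{v\in V}$ that are not indexed by $\Xi$, and let $\bbT_\Xi$ be the set of all vectors so obtained. As the image of a homomorphism of algebraic tori, it is a closed subtorus of $(\bbC^*)^\Xi$.

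\begin{definition}\label{def:type}
These data form a {\it type} if the following conditions hold.
\begin{enumerate}
\item Let $e$ be an edge from $v$ to $v'$. If $m_{e,i}<0$, then $(v,i)\notin\Xi$. If $m_{e,i}>0$, then $(v',i)\notin\Xi$. If $m_{e,i}=0$, then $\Xi$ contains both pairs or neither.
\item $\dim_\bbC\bbT_\Xi\le|E|-1$.
\end{enumerate}
\end{definition}

Put $\Sigma_0=S$, and $\Sigma_v=\bbC$ for $v\ne0$.

\begin{definition}\label{def:bubbled}
A {\it bubbled solution} consists of a type, a point $(\ell_v)\in\bbT_\Xi$, distinct interior points $z_e\in\Sigma_v$ for the edges $e$ leaving each $v$, and maps
\[\hat u_v:\Sigma_v\setminus\{z_e\}\to\Pi^{-1}(\ell_v)\]
with the following properties.
\begin{enumerate}
\item For each edge $e$ from $v$ to $v'$, the maps $(z-z_e)^{-m_e}\cdot\hat u_v$ and $z^{-m_e}\cdot\hat u_{v'}$ extend smoothly over $z_e$ and $\infty$, with the same value in $\widehat X$. In particular, the projections $u_v$ to $X$ form a strip with trees of spheres attached.
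\item The strip $u_0$ has finite energy and satisfies the boundary and asymptotic conditions of a solution. If $v\ne0$ and $u_v$ is constant, at least two edges leave $v$.
\item For some ordering of the frames of all the $u_v$ together, each $\hat u_v$ satisfies the lift of \eqref{eq:main} to $\widehat X$. The $\xi_j$ are computed from the whole list by \eqref{eq:xi}, and the sum in \eqref{eq:main} runs over the frames of $u_v$.
\end{enumerate}
In (3), suppose a sphere belongs to the tree attached at $z\in S^\circ$. On it we use the constant structure $\widehat J_z$ and omit $\xi_0$. In \eqref{eq:xi} we use $z$ as the center of each of its frames.

The {\it index} of a bubbled solution is the index of a Cauchy--Riemann operator on $u_0^*\Tlog$ with the given boundary and asymptotic conditions, plus $2\sum_{v\ne0}c_1(\Tlog)[u_v]$.
\end{definition}

Every nonconstant sphere in a bubbled solution has an active frame. Otherwise its equation would be unperturbed, contradicting the choice of $F$.

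\begin{definition}
A Floer datum, continuation datum or homotopy is {\it regular} if its ends are regular, all branches are transversal to zero, and every bubbled solution has index at least $3$, $2$ or $1$, respectively.
\end{definition}

A regular Floer datum is also regular as a constant continuation datum. Theorem \ref{thm:regular} rests on the next two propositions.

\begin{prop}\label{prop:compact}
Let $u_n$ be solutions from $p$ to $q$ with fixed index and action bounded above. After passing to a subsequence, there are a chain $\mathbf u_1,\dots,\mathbf u_k$ of solutions or bubbled solutions from $p$ to $q$, and integers $\mu_1,\dots,\mu_l\ge\min(N_{L_0},N_{L_1})$, such that
\begin{equation}\label{eq:index}
\ind u_n=\sum\ind\mathbf u_j+\sum\mu_j .
\end{equation}
For a continuation datum, or a homotopy with $R_n$ bounded, one member of the chain belongs to that datum. If $R_n\to\infty$, one member belongs to each of the two concatenated data. All other members belong to Floer data. If $l=0$ and no member is bubbled, then $u_n$ converges to the chain as a broken solution.
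\end{prop}

\begin{prop}\label{prop:trans}
Data can be made regular by the changes described in Theorem \ref{thm:regular}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Only (2) remains to be shown. The Lagrangians are oriented, so $\mu_j\ge2$. By transversality, a solution for a Floer datum has index at least $1$ unless it is constant. A solution for a continuation datum has index at least $0$, and one for a homotopy has index at least $-1$.

For a continuation datum, the left side of \eqref{eq:index} is at most $1$, while a bubbled member or a term $\mu_j$ would make the right side at least $2$. For a homotopy the corresponding bounds are $0$ and $1$. For a Floer datum the left side is at most $2$, which excludes bubbled members. If a term $\mu_j$ occurs, then $\ind u_n=\mu_j=2$ and all members are constant. So $p=q$, and we are in the exceptional case.
\end{proof}

\subsection{Limits of Solutions}

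In this subsection we prove Proposition \ref{prop:compact}. We pass to subsequences without further comment.

\smallskip\noindent{\bf Step 1} ({\it Convergence away from finitely many points}).
By \eqref{eq:energy} and Lemma \ref{lem:frames}, the energies and the numbers of frames are bounded. So we may assume that $u_n$ solves \eqref{eq:main} for an ordered list $(f_j,\phi_{j,n})$, $j=1,\dots,N$, whose weights converge.

Consider any sequence of translates, still denoted by $u_n$. Each $\phi_{j,n}$ converges in $\Aff$, or shrinks to a point of $S$, or escapes to an end. Suppose that the $j$-th frame does not escape. Because of the conditions at infinity on $\eta$, a term of $\xi_{j,n}$ tends to zero unless all the centers involved converge in $S^\circ$. Hence $\xi_{j,n}\to0$ if the frame shrinks to a boundary point. For the frames whose centers converge in $S^\circ$, the limits of the $\xi_{j,n}$ are given by \eqref{eq:xi} for the limiting datum, applied to the limiting positions and weights of these frames alone.

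Away from the points to which frames shrink, the coefficients of the equation converge smoothly. So the energy concentrates at only finitely many points. By Lemma \ref{lem:frames}\,(1), these include the points to which frames shrink. Elsewhere $u_n$ converges in $C^\infty_{\rm loc}$, and the limit extends to a smooth map $u_0:S\to X$ by removal of singularities.

Since the structures and the vector fields are logarithmic, $s_i\circ u_0$ satisfies a linear Cauchy--Riemann equation. It does not vanish on $\partial S$, so its zeros are isolated and have positive multiplicity. As $s_i\circ u_n$ has no zeros, $u_0$ can meet $\cD$ only at interior concentration points.

A part of the strip on which each segment of unit length has energy less than $\hbar$ contains no frame. So the usual argument for the breaking of strips applies. It gives finitely many sequences of translations whose limits form a chain from $p$ to $q$, with no loss of energy in between. It remains to study the concentration points of each limit.

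\smallskip\noindent{\bf Step 2} ({\it Boundary points}).
Let $B_\delta$ be the half disk of radius $\delta$ around a concentration point on $\partial S$. The frames shrinking to this point have $\xi_{j,n}\to0$, so the $L^2$-norms of their terms tend to zero. The other terms are uniformly bounded on $B_\delta$. Therefore
\[\lim_{\delta\to0}\lim_{n\to\infty}\int_{B_\delta}|du_n^{0,1}|^2=0,\qquad\text{and hence}\qquad
\lim_{\delta\to0}\lim_{n\to\infty}\int_{B_\delta}u_n^*\Omega>0 .\]
The half circle bounding $B_\delta$ is mapped into a small ball of $M$ centered on the Lagrangian. We close up $u_n|_{B_\delta}$ in this ball. If the boundary condition moves, we also push the boundary onto the Lagrangian at the concentration point. These modifications have arbitrarily small area. The result is a disk {\it in $M$} of positive area. By monotonicity its Maslov index is at least the minimal Maslov number. These indices are bounded, and they are the integers $\mu_j$.

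\smallskip\noindent{\bf Step 3} ({\it Interior points}).
Let $B$ be a small disk around an interior concentration point $z_*$. We use Gromov's graph construction. Take one copy of $\bbP^1$ for each frame that converges in $\Aff$ or shrinks to $z_*$, and put
\[\widetilde X=B\times\textstyle\prod_j\bbP^1\times X,\qquad \tilde u_n(z)=\big(z,(\phi_{j,n}^{-1}(z))_j,u_n(z)\big).\]
The expression $\nu_n=\sum\xi_{j,n}(w_j,x)\,d\re w_j+\xi_0\,d\tau$ is a smooth $1$-form on $B\times\prod\bbP^1$ with values in vector fields on $X$. For a tangent vector $(\dot y,\dot x)$ of $\widetilde X$, define
\[\widetilde J_n(\dot y,\dot x)=\big(\sqrt{-1}\,\dot y,\ J_z(\dot x-\nu_n(\dot y))+\nu_n(\sqrt{-1}\,\dot y)\big).\]
These almost complex structures converge smoothly. They are tamed by the sum of $\Omega$ and a large multiple of the product K\"ahler form. The maps $\tilde u_n$ are $\widetilde J_n$-holomorphic and have bounded energy.

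Apply Gromov compactness \cite[Chapters 4, 5]{MS} at every interior concentration point. We obtain a rooted tree and maps $\psi_{v,n}\in\Aff$, with $\psi_{0,n}={\rm id}$, such that $\tilde u_n\circ\psi_{v,n}$ converges away from the nodes and no energy is lost in the necks. At least two edges leave each constant sphere. For an edge $e$ from $v$ to $v'$, we have
\[\psi_{v,n}^{-1}\psi_{v',n}(z)=z_{e,n}+\sigma_{e,n}z,\qquad z_{e,n}\to z_e,\quad\sigma_{e,n}\to0 .\]
Let $u_v$ be the $X$-components of the limits.

If $\phi_{j,n}$ shrinks to $z_*$, the $j$-th coordinate of the limit has degree one on one sphere $v$ and is constant on all other components. Then $\psi_{v,n}^{-1}\phi_{j,n}$ converges in $\Aff$ to a frame of $u_v$. In particular $u_v$ is nonconstant, which gives the stability condition in Definition \ref{def:bubbled}\,(2). Distinct frames have distinct limits, by separation. Each active frame of any $u_v$ is such a limit, or a limit in $\Aff$ if $v=0$, because it has a continuation. Together with Step 1, this shows that the $u_v$ satisfy the projection to $X$ of the equations in Definition \ref{def:bubbled}\,(3).

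\smallskip\noindent{\bf Step 4} ({\it Convergence of the normal directions}).
Fix $i$. For a vector field $\xi$ coming from $\Tlog$, we have $\nabla_\xi s_i=c(\xi)s_i$ with a smooth function $c(\xi)$. Give $\cL_i$ over $\widetilde X$ the connection $\widetilde\nabla_n=\nabla-c(\nu_n)$, where $\nabla$ is the connection of $J_z$ in the directions of $X$ and is trivial in the others. Then
\[\widetilde\nabla_ns_i(\dot y,\dot x)=\nabla s_i(\dot x-\nu_n(\dot y))\]
is complex linear for $\widetilde J_n$, and the connections converge smoothly. So $\zeta_n=s_i\circ u_n$ is a holomorphic section of $\tilde u_n^*\cL_i$ without zeros. Write $\widetilde\nabla_n\zeta_n=g_n\,dz\otimes\zeta_n$. The form $d(g_n\,dz)$ is the pullback of the curvature. Hence $k_n=\partial g_n/\partial\bar z$ satisfies $|k_n|\le C|d\tilde u_n|^2$ and is bounded in $L^1(B)$. By the Cauchy integral formula,
\[g_n(z)=\frac1\pi\int_B\frac{k_n(w)}{z-w}+g_n^{\rm hol}(z).\]
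The holomorphic term is bounded near $z_*$, because $g_n$ converges on $\partial B$.

Pull back $g_n\,dz$ by $\psi_{v,n}$ for some $v\ne0$. The holomorphic term tends to zero. The first term becomes the Cauchy transform of the rescaled measure. These measures have bounded mass, and they converge smoothly away from the nodes. So they converge vaguely on $\bbC$ to the sum of a smooth density of size $O(|z|^{-4})$ and point masses at the nodes. The Cauchy kernel vanishes at infinity. It follows that the pulled back forms converge in $C^\infty_{\rm loc}$ away from the nodes, to a form $g\,dz$ with $g=O(|z-z_e|^{-1})$ at $z_e$ and $g=O(|z|^{-1})$ at infinity.

Choose $c_{v,n}\in\bbC^*$ so that $c_{v,n}^{-1}\,\zeta_n\circ\psi_{v,n}$ has a nonzero limit at one point other than a node. Integrating along paths, we find that these sections converge away from the nodes to a holomorphic section $\zeta_v$ without zeros. The bounds on $g$ show that $\zeta_v$ has polynomial growth at the nodes and at infinity, so it is meromorphic. On the root we put $c_{0,n}=1$ and $\zeta_0=s_i\circ u_0$.

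\smallskip\noindent{\bf Step 5} ({\it The necks}).
Let $e$ be an edge from $v$ to $v'$. In the coordinate of $v$, consider the annulus
\[A_n=\{\,|\sigma_{e,n}|/\delta\le|z-z_{e,n}|\le\delta\,\}.\]
For small $\delta$ and large $n$, its image lies in a small ball of $\widetilde X$, over which we trivialize $\cL_i$. The function $\zeta_n$ has the same winding number $m=m_{e,i}$ on both boundary circles. Hence
\[\zeta_v\sim\alpha(z-z_e)^m\ \text{ at }z_e,\qquad \zeta_{v'}\sim\alpha'z^m\ \text{ at }\infty,\]
with $\alpha,\alpha'\ne0$. The function $h_n=\log(\zeta_n/(z-z_{e,n})^m)$ is single-valued on $A_n$, and $|\bar\partial h_n|\le C|d\tilde u_n|$. In cylindrical coordinates, the derivative of the mean of $h_n$ over a circle is therefore bounded by a constant times the mean of $|d\tilde u_n|$.

On a holomorphic cylinder of small energy $\mathsf e$, the derivative at distance $s\ge1$ from the boundary is at most $C\sqrt{\mathsf e}\,\exp(-cs)$. This is \cite[Lemma 4.7.3]{MS} combined with the mean value inequality. We apply it to a slightly larger annulus. It shows that the means of $h_n$ over the two boundary circles of $A_n$ differ by $O(\sqrt{\mathsf e})$. This tends to zero as $n\to\infty$ and then $\delta\to0$. Exponentiating, we obtain
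\begin{equation}\label{eq:neck}
\frac{c_{v',n}\,\alpha'}{c_{v,n}\,\alpha\,\sigma_{e,n}^{m}}\longrightarrow1 .
\end{equation}
Relations of this kind between rescaling and gluing parameters are also the main step in \cite{T1}.

\smallskip\noindent{\bf Step 6} ({\it The type of the limit}).
Moving outward from the root, multiply the $\zeta_v$ by constants so that $\alpha'=\alpha$ at every node. By \eqref{eq:neck}, we can then take $c_{v,n}=\ell_v(\sigma_n)_i$. Doing this for all $i$, we get
\[\ell_v(\sigma_n)^{-1}\cdot(u_n,s\circ u_n)\circ\psi_{v,n}\longrightarrow\hat u_v\]
away from the nodes, and Definition \ref{def:bubbled}\,(1) holds. The map $(u_n,s\circ u_n)$ solves the lifted equation, which is $\bbT$-invariant. So (3) holds too. Applying $\Pi$, we see that $\ell_v(\sigma_n)$ converges to some $\ell_v\in\bbC^d$, and that $\Pi\circ\hat u_v=\ell_v$.

Let $\Xi$ index the nonzero entries of $(\ell_v)$. Then $(\ell_v)\in\bbT_\Xi$, because $\bbT_\Xi$ is closed. Definition \ref{def:type}\,(1) follows from $\ell_{v'}(\sigma_n)=\ell_v(\sigma_n)\sigma_{e,n}^{m_e}$ and $\sigma_{e,n}\to0$. If $\bbT_\Xi$ had dimension $|E|$, the homomorphism $(\bbC^*)^E\to\bbT_\Xi$ would be a finite covering, hence proper. Then $\sigma_n$ would have a subsequence converging in $(\bbC^*)^E$, which is false. This proves Definition \ref{def:type}\,(2), so the limit is a bubbled solution.

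Finally, for large $n$ the map $u_n$ is homotopic in $X$ to the connected sum of the members of the chain and the disks of Step 2. The index of a Cauchy--Riemann operator on the pullback of $\Tlog$ is homotopy invariant and additive, and $\Tlog|_M=TM$. This gives \eqref{eq:index}. If there are no concentration points, Step 1 gives convergence to a broken solution in $M$. The proof of Proposition \ref{prop:compact} is complete. \qed

\subsection{Transversality}

We now prove Proposition \ref{prop:trans}. We treat solutions together with bubbled solutions, as the case $E=\emptyset$. The use of $\Tlog$ for the deformation theory follows \cite{T2}.

\smallskip\noindent{\bf Step 1} ({\it The Fredholm problem}).
Fix a type. Put $q_v(z)=\prod(z-z_e)^{m_e}$, where the product is over the edges leaving $v$, and write $\hat u_v=q_v\cdot\check u_v$. Then $\check u_v$ extends over the points $z_e$ and satisfies
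\[\Pi\circ\check u_v=\ell_vq_v .\]
The right side is a polynomial, by Definition \ref{def:type}\,(1). Near $\infty$ on a sphere, multiplying $\check u_v$ by the appropriate power of $z$ gives a map that extends over $\infty$. It satisfies a constraint of the same form, whose right side is again holomorphic. Since $\Pi$ is a submersion, $\check u_v$ is thus a section of a submersion over $S$ or $\bbP^1$. This submersion depends smoothly on $(z_e)$ and $(\ell_v)$, and its vertical tangent bundle is the pullback of $\Tlog$. Near the ends of $S$ we use the map $u_0$ into $M$ itself.

These sections, of class $W^{k,4}$, form a Banach manifold together with the parameters $(z_e)$ and $(\ell_v)\in\bbT_\Xi$. By Definition \ref{def:type}\,(1), the two values to be matched at a node lie in the same fiber of $\Pi$. So each node imposes $\dim X$ independent conditions. Since $\Pi$ and $\ell_vq_v$ are holomorphic, the equation takes values in $(0,1)$-forms with coefficients in $u_v^*\Tlog$. As before, it has finitely many local branches. A sphere contributes $\dim X+2c_1(\Tlog)[u_v]$ to the index, and there are as many spheres as nodes. So near a bubbled solution $\mathbf u$ the branches are Fredholm of index
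\begin{equation}\label{eq:dim}
\ind\mathbf u+2|E|+2\dim_\bbC\bbT_\Xi ,
\end{equation}
plus $1$ for a homotopy. We choose $k$ so large that evaluation at the moving nodes is differentiable enough for the Sard--Smale theorem in this index.

\smallskip\noindent{\bf Step 2} ({\it Surjectivity of the universal operator}).
Let the data vary in a separable Banach manifold of the smooth changes allowed in Theorem \ref{thm:regular}. As usual, we obtain its model space by completing the span of a countable dense set of compactly supported variations, in a norm that dominates all derivatives. For a Floer datum, supports are understood modulo translation, and we keep $J_t$ so close to its original value that $F$ detects it and $\epsilon$ is small. For a homotopy the variations vanish at $R=0$, where regularity is already known.

We claim that the linearization of a branch, including the variations of the data, is surjective at each zero. We keep $(z_e)$, $(\ell_v)$ and $R$ fixed. By elliptic regularity we may take $k=1$. The image is closed. Let $\lambda=(\lambda_v)\in L^{4/3}$ annihilate it.

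Suppose that there are $l\ge1$ active frames in total, with positions $y\in P^l$. A variation $\dot\eta_l$ enters \eqref{eq:xi} only through the set $I$ of all active frames. So it changes $\xi_j$, for $j\in I$, by
\[\epsilon\,d\Theta\Big(\prod_{k\in I}\chi_k\cdot\dot\eta_l(y)_j\Big).\]
The map $d\Theta$ is pointwise invertible, and $\dot\eta_l(y)$ ranges over a dense subset of $\mathcal E^l$. Thus the $\xi_j$ vary independently, even if several frames have the same position and the same image in $X$. It follows that $\lambda$ vanishes on the disk $\phi_j(\Delta)$ of each active frame.

The terms of the linearization that come from varying frames and weights are supported in these disks. Here we use that a weight has zero derivative wherever it vanishes. So $\lambda$ annihilates the image of the remaining operator $D$, which is a real Cauchy--Riemann operator on each component. This is also true if $l=0$. Away from the nodes, $\lambda_v$ is then smooth and satisfies $D^*\lambda_v=0$. By unique continuation, $\lambda_v=0$ on every component with an active frame. In particular this holds on all nonconstant spheres.

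Next consider the root. For a continuation datum or a homotopy, varying $\xi_0$ shows that $\lambda_0$ vanishes on a disk, hence everywhere. For a Floer datum, suppose that $u_0$ is nonconstant and has no active frame. Then it is $J_t$-holomorphic. By \cite[Theorem 4.3]{FHS}, there is an open dense set of points $(\tau,t)$ at which $\partial_\tau u_0\ne0$ and at which $u_0(\tau,t)$ differs from both limits and from $u_0(\tau',t)$ for all $\tau'\ne\tau$. Near the ends, such points are mapped to the interior of $K$. A variation of $J_t$ there does not affect the equation on constant spheres, and $\lambda$ vanishes on the other spheres. So the usual localized variation shows that $\lambda_0$ vanishes at these points. Hence $\lambda_0=0$.

Thus $\lambda$ is supported on components where $u_v$ is constant, and the root can be among them only for a Floer datum. On a constant root, $D$ is an isomorphism because the Lagrangians are transversal. On a constant sphere, $\check u_v$ is constant and $D$ is the standard operator $\bar\partial$ on a trivial bundle. It is surjective even with a prescribed value at $\infty$. Moving outward from the root, we can therefore solve $D\dot u=\theta$ on all these components for any $\theta$, and extend $\dot u$ over the others so that it matches at the nodes. This gives $\lambda=0$ and proves the claim.

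\smallskip\noindent{\bf Step 3} ({\it The dimension count}).
There are countably many types, and each universal space is covered by countably many local descriptions. By the Sard--Smale theorem, for generic data all branches for all types are transversal to zero. For $E=\emptyset$ this is the first requirement of regularity.

Let $E\ne\emptyset$. Take $g_v\in\Aff$ for $v\ne0$, and let $g_0$ be the identity or, for a Floer datum, a real translation. Let $a_v$ be the linear coefficient of $g_v$, and put $\sigma_e=a_{v'}/a_v$ for an edge $e$ from $v$ to $v'$. Define
\[\hat u_v\mapsto\ell_v(\sigma)^{-1}\cdot\hat u_v\circ g_v,\qquad z_e\mapsto g_v^{-1}(z_e),\qquad\ell_v\mapsto\ell_v(\sigma)\ell_v .\]
Both values at the node $e$ are multiplied by $a_v^{m_e}\ell_v(\sigma)^{-1}$, so they still match. Frames are natural under affine maps. Hence a neighborhood of the identity acts continuously on the zero set of each branch. The stabilizers are finite: a stabilizing $g_v$ acts freely on the finite nonempty set of frames of a nonconstant sphere, fixes two points of a constant sphere, and fixes a point of the root.

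By invariance of domain, the zero set has dimension at least $4|E|$, and at least $4|E|+1$ for a Floer datum. By Definition \ref{def:type}\,(2), the number \eqref{eq:dim} is at most $\ind\mathbf u+4|E|-2$. So $\ind\mathbf u$ is at least $3$ for a Floer datum, $2$ for a continuation datum and $1$ for a homotopy. This proves Proposition \ref{prop:trans}. \qed

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Independence of the Floer Datum}

The compactification $X$, the sections $s_i$, the metrics and the cutoff functions remain fixed.

\begin{prop}\label{prop:joined}
Regular Floer data that are joined have isomorphic Floer homology groups. The isomorphism respects the splitting over components of the path space.
\end{prop}

\begin{proof}
Choose regular continuation data in both directions, with maps $\Phi$ and $\Phi'$. Choose a regular homotopy from the constant datum $\mathfrak d_0$ to their concatenation. The constant datum induces the identity, because its solutions of index $0$ are the constant strips, which have no frames. With the usual signs, Lemma \ref{lem:glue} gives
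\[\partial\Phi=\Phi\partial,\qquad\partial\Phi'=\Phi'\partial,\qquad\Phi'\Phi-{\rm id}=\partial\mathfrak H+\mathfrak H\partial .\]
So $\Phi$ and $\Phi'$ preserve $\ker\partial^2$. The projection onto $\ker\partial^2$ in \eqref{eq:split} commutes with $\partial$. Composing $\mathfrak H$ with it, we see that $\Phi'\Phi$ is chain homotopic to the identity on $\ker\partial^2$. The same holds for $\Phi\Phi'$.
\end{proof}

We now compare arbitrary regular data for a given transversal pair. By Proposition \ref{prop:joined}, we can make $\epsilon$ as small as we like, changing $\eta$ and $J_t$ slightly to keep the datum regular. We can then enlarge $F$, extending $\eta$ by zero on tuples that involve a new function. The new frames do not enter the equation, and each ordering of the old frames has the same number of extensions. So regularity and the operator $\partial$ are unchanged.

Together with Lemma \ref{lem:detect}, these two operations allow us to join data along any deformation of $J_t$ tamed by a single $\Omega$. In particular, we can deform $J_t$ to a nearly constant path. A path in $\mathcal J(K)$ can be divided into finitely many pieces, each tamed by a single form, and the form itself does not enter the equation. So the group is independent of the datum for a given $K$. It is independent of $K$ by Lemma \ref{lem:J}.

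Given Hamiltonian isotopies between two transversal pairs, choose $K$ containing their supports. Proposition \ref{prop:joined} then shows that the two groups are isomorphic. For a pair that is not transversal, we define $HF$ by any transversal Hamiltonian perturbation. This proves Item (2) of Theorem \ref{main}.

\subsection{Floer Homology with Rational Coefficients}

Call a component $o$ of the path space {\it monotone} if, for some $c>0$, every loop in $o$ has area equal to $c$ times its Maslov index. In this case there is a function $\mathsf a$ on the intersection points in $o$ such that
\[\mathcal A(u)=c\ind u+\mathsf a(p)-\mathsf a(q)\]
for all strips $u$ in $M$ from $p$ to $q$. So the sums in \eqref{eq:d} are finite, and setting $T=1$ defines an operator $\partial_\bbQ$ over $\bbQ$. In the basis $T^{-\mathsf a(p)}p$ we have $\partial=T^c\partial_\bbQ$. Hence $\partial_\bbQ^2$ is diagonal, and the summand of $HF$ belonging to $o$ is $H(\ker\partial_\bbQ^2,\partial_\bbQ)\otimes\Lambda$.

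If one Lagrangian is simply connected, a loop of paths can be capped off in it to give a disk with boundary on the other. So every component is monotone, as in \cite[Subsection 2.1]{DF3}.

Suppose instead that $L_0$ is Hamiltonian isotopic to $L_1$. Let $o_0$ be the component that corresponds under the isotopy to the constant paths in $L_1$. A loop based at a constant path is a disk, and the isotopy preserves the areas and indices of loops. So $o_0$ is monotone. The other summands of $HF$ vanish by Proposition \ref{prop:joined}, since they have no generators when $L_0$ is the graph of a small exact form. This proves Item (3).

\subsection{The Spectral Sequence}

We follow Oh's argument \cite{Oh2}, in the algebraic form of \cite{Bi}, with one additional step for the splitting \eqref{eq:split}.

Let $L_1=L$, and let $L_0$ be the graph of $\delta\,dh$ in a Weinstein neighborhood $W\subset K$, where $h$ is a Morse function. Fix $(\Omega,J)$, $F$ and $\epsilon$. Choose regular data with $J_t\to J$ as $\delta\to0$. We work over $\bbQ$, and write $C$ for the vector space generated by the critical points.

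Pushing the boundary of a strip $u$ from $p$ to $q$ onto $L$ gives a disk $\alpha$ in $M$, and
\[\ind u=|p|-|q|+\mu(\alpha),\qquad\mathcal A(u)=c\mu(\alpha)+O(\delta).\]
Here $|p|$ is the Morse index of $h$ or of $-h$, according to the sign convention on $T^*L$. Solutions have nonnegative action. So for small $\delta$ we have $\mu(\alpha)=kN_L$ with $k\ge0$. Accordingly
\[\partial=\partial_0+\partial_1+\cdots,\qquad\deg\partial_k=kN_L-1 .\]
If $N_L=\infty$, only $\partial_0$ occurs.

A solution with $k=0$ has energy $O(\delta)$, by \eqref{eq:energy}. For small $\delta$ it has no frames, by Lemma \ref{lem:frames}\,(1), so it is $J_t$-holomorphic. By the mean value inequality, its derivative tends to zero uniformly as $\delta\to0$. Hence it stays in $W$. The same estimate applies to holomorphic strips in $T^*L$, for an extension of $J_t$ that is standard at infinity. So $(C,\partial_0)$ is the ordinary Floer complex of the pair in $T^*L$. Its homology is $H_*(L;\bbQ)$; see \cite{Fl2} and, for signs, \cite[Section 12]{Se}.

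The operator $Q=\partial^2$ is diagonal, so it has degree $0$. It commutes with $\partial$, and hence with each $\partial_k$. Comparing degrees, we find that $Q=0$ unless $N_L=2$, in which case
\[Q=\partial_0\partial_1+\partial_1\partial_0 .\]
On $\im Q$, the operator $Q$ is both invertible and null-homotopic with respect to $\partial_0$. So $(\im Q,\partial_0)$ is acyclic, and
\[H(\ker Q,\partial_0)=H(C,\partial_0)=H_*(L;\bbQ).\]

This finishes the proof if $N_L=\infty$. Otherwise let $x$ have degree $-N_L$, and give $\ker Q\otimes\bbQ[x,x^{-1}]$ the differential $\sum x^k\partial_k$. The filtration by powers of $x$ is finite in each degree. Multiplication by $x$ identifies the columns of its spectral sequence. Setting $x=1$, we obtain a spectral sequence from $H(\ker Q,\partial_0)$ to $H(\ker Q,\partial)$. If we call its initial page $E^2$, the differential of $E^r$ has degree $(r-1)N_L-1$. This proves Item (4) and completes the proof of Theorem \ref{main}. \qed

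\section{Possible Generalizations}\label{sec:gen}

We end with three problems that are not solved here.

\subsection{Disk Potentials and $A_\infty$-Structures}
Our perturbations vanish at the boundary of the strip, because monotonicity lets us discard disk bubbles without studying them. To compute $\partial^2$, or to construct the $A_\infty$-structures conjectured in \cite[Section 6]{DF3}, one has to perturb disks as well. Frames make sense on the upper half plane and are natural under its real affine group. This suggests requiring $\eta$ to converge near $\partial S$ to data chosen for disks.

\subsection{Divisors with Self-Intersections}
Case (II) allows arbitrary singularities, but in case (I) the components of $\cD$ are embedded. For a symplectic normal crossing divisor with self-intersections, the bundle $\widehat X$ exists only locally. Since bubble trees are simply connected, we expect that the argument can be adapted to this case.

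\subsection{Integer Coefficients}
Denominators enter only through the average over orderings. It would be interesting to know whether the methods behind the integral theory of \cite{Ra} can be combined with logarithmic limits to prove Theorem \ref{main} over $\bbZ$.

\end{document}
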